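\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,natbib,algorithm}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\BI}{\emph{Block-Impute}}

\title{\bf Matrix Completion from an Arbitrary Pattern of Entries; Statistical and Algorithmic Theory for \BI}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sharp guarantees for efficient matrix completion require a pattern of observed entries that is nearly uniform or has a special structure. This paper removes all conditions on the pattern, for matrices whose row and column factors are drawn independently of it. We give a polynomial-time algorithm, \BI, with the following property. For every pattern, it recovers each entry of a rank-$r$ matrix that the pattern would determine, with unlimited computation, at rank $\mu r\log^C(n+d)$. Here $n\times d$ is the size of the matrix and $\mu$ is its incoherence. No method can recover an entry that is undetermined at rank $r$. Thus, for bounded $\mu$, computation and identifiability agree on every pattern and every entry, up to a polylogarithmic factor in the rank. With $m$ noisy entries from an arbitrary unknown sampling distribution, we attain the prediction rate $\mu r(n+d)/m$, up to logarithms, in polynomial time. These guarantees do not depend on the condition number.
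\end{abstract}

\noindent{\it Keywords:} deterministic sampling, completable closure, weighted nuclear norm, \emph{softImpute}, expander decomposition

\section{Introduction}

Recommender systems, sensor positioning and citation analysis all lead to a low-rank matrix of which only some entries are seen. Since \citet{CR}, most of the theory has supposed that these entries are sampled uniformly, and that case is now understood very well. Nuclear norm minimization succeeds at the optimal sample size \citep{Hariri,Yan}, non-convex methods come close to it \citep{CLY}, and the minimax rate under noise is known \citep{KLT}. Popular algorithms iterate a thresholded singular value decomposition. They include \emph{softImpute} \citep{MHT} and the \emph{Adaptive-Impute} algorithm of \citet{CKR}, who derive threshold levels and error rates from the uniform model. The data on which these algorithms are run, such as movie ratings or triangular citation matrices \citep{HR}, are far from uniformly sampled.

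For a general pattern, identifiability and computation have been studied separately. \citet{SC}, \citet{KTT} and \citet{PBN} describe when a pattern determines an entry of a generic low-rank matrix. Their criteria give no efficient way to find the entry in general, and with worst-case values the problem is hard \citep{HMRW}. Efficient algorithms are known in rank one \citep{CD} and for special patterns: near-Ramanujan graphs \citep{BJ}, dense patterns \citep{Chatterjee}, supersets of a uniform sample \citep{CG,KLLST}, overlapping observed blocks \citep{BY,ZDK}, and certain explicit families of graphs \citep{Cosse}. There is a similar gap under noise. The rate $r(n+d)/m$ is attained efficiently for product or nearly uniform sampling distributions \citep{NW,Klopp}. For arbitrary distributions, the efficient guarantees we know are of order $\sqrt{r(n+d)/m}$ \citep{FS,CZ}.

We close both gaps, up to logarithms and incoherence, in the latent factor model. Let $\cl_k(\Omega)$ be the set of entries that a pattern $\Omega$ determines at rank $k$. For \emph{every} $\Omega$, \BI{} recovers a set of entries $\hat\Omega$ with
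\[
\hat\Omega\supseteq\cl_R(\Omega),\qquad R=\lceil\mu r\log^C(n+d)\rceil
\]
(Theorem \ref{thm:main}), whereas for continuously distributed factors no method goes beyond $\cl_r(\Omega)$. Under noise, a degree-weighted \emph{softImpute} with piecewise thresholds attains the fast rate for every sampling distribution (Theorems \ref{thm:noise} and \ref{thm:pred}). The price is that the factors are random, while most results cited above hold for fixed matrices.

The proof has two parts. First, a weighted nuclear norm completes any pattern with a weak spectral gap and degrees nearly linear in $r$. We adapt the golfing scheme of \citet{Gross} to use fresh rows and columns, since a fixed pattern offers no fresh entries. Random vertex partitions were used for generic rigidity by \citet{KLM}. Second, an elimination procedure finds and merges such pieces, and discards a row or column only when it cannot help at rank $R$. This part draws on expander decomposition \citep{KVV} and on the body-and-bar view of rigidity \citep{Tay}.

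Section \ref{sec:model} gives the model. Section \ref{sec:alg} presents \BI, and Section \ref{sec:noise} treats noise. Section \ref{sec:disc} discusses what remains open. The proofs are in Section \ref{sec:proofs}.

\section{The model setup}\label{sec:model}

Put $N=n+d$, which we take to exceed an absolute constant. The letter $C$ denotes absolute constants. An \emph{index} is a row or a column. The unknown $n\times d$ matrix is
\[
M_0=U\Lambda V^T,\qquad (M_0)_{ij}=u_i^T\Lambda v_j,
\]
where $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_r)$ is fixed and $\lambda_1\ge\dots\ge\lambda_r>0$ are arbitrary.

\begin{assumption}\label{ass}
The vectors $u_i\in\R^r$ are i.i.d., the vectors $v_j\in\R^r$ are i.i.d., and the two families are independent. Moreover $\E u_iu_i^T=\E v_jv_j^T=I$, and $|u_i|^2,|v_j|^2\le\mu r$.
\end{assumption}

\begin{remark}
Any two bounded distributions with nonsingular second moments take this form after a change of basis. They need not be centered. The uniform factors in the simulations of \citet{CKR} have $\mu=3$. Gaussian factors are covered with $\mu=C(1+r^{-1}\log N)$, after conditioning on the high-probability event that all their norms are bounded accordingly.
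\end{remark}

The pattern $\Omega\subseteq[n]\times[d]$ is any fixed set, and $\cP_\Omega$ sets the entries outside $\Omega$ to zero. To define identifiability at rank $k$, take generic (algebraically independent) $\bp_i,\bq_j\in\R^k$. The \emph{completable closure} $\cl_k(\Omega)$ of \citet{KTT} consists of the pairs $(i,j)$ for which the gradient of $\langle\bp_i,\bq_j\rangle$, in all the variables, lies in the span of the gradients indexed by $\Omega$. These are the entries of a generic rank-$k$ matrix that $\Omega$ determines up to finitely many values.

\begin{proposition}\label{prop:converse}
If the factors have densities and $e\notin\cl_r(\Omega)$, then any estimator based on $\cP_\Omega(M_0)$ equals $(M_0)_e$ with probability zero.
\end{proposition}

\section{\BI{} algorithm}\label{sec:alg}

\subsection{Completing one well-connected piece}

Consider weights $w_{ij}\ge0$ on a submatrix, with support $E$ and total $W$. Partition its rows into \emph{groups}, and likewise its columns. Each group is either a \emph{single} index or is \emph{tied}. Tied groups will come from submatrices that are already solved. Write $w(a,b)$ for the weight between two sets of indices, and $w_x$, $w_a$ for the total weight at an index $x$ or a group $a$. We call this a \emph{$(D,\phi)$-design}, with $0<\phi\le1$, if all $w_x\ge1$, $W\le N^6$, and:
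\begin{enumerate}
\item[(i)] $w(a,y)\le w_a/D$ for every group $a$ and index $y$ on the opposite side;
\item[(ii)] $w_x\le w_a/D$ and $w_{xy}\le w_a/D^2$ for all $y$, whenever $x$ is in a tied group $a$;
\item[(iii)] the matrix $\big(w(a,b)/\sqrt{w_aw_b}\big)$, indexed by row and column groups, has second singular value at most $1-\phi$.
\end{enumerate}
A matrix $Z$ is \emph{admissible} if, for each tied row group $a$, the columns of $Z_{a,\cdot}$ lie in the column space of $U_{a,\cdot}$, and similarly for $Z^T$, $V$ and tied column groups. With the weighted nuclear norm $\|Z\|_w=\|(\sqrt{w_iw_j}\,Z_{ij})\|_*$ of \citet{SS}, we solve
\begin{equation}\label{eq:prog}
\min\|Z\|_w\quad\text{subject to $Z$ admissible and }\cP_E(Z)=\cP_E(M_0).
\end{equation}

\begin{theorem}\label{thm:piece}
There is an absolute constant $C_0$ with the following property. Under Assumption \ref{ass}, fix a $(D,\phi)$-design with $D\ge\mu r(\phi^{-1}\log N)^{C_0}$. With probability at least $1-e^{-\log^2N}$, the corresponding submatrix of $M_0$ is the unique solution of \eqref{eq:prog}.
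\end{theorem}

\begin{remark}
Call a design \emph{plain} if $w=\one_E$ and all groups are single. This is just a bipartite graph with minimum degree at least $D$ and spectral gap at least $\phi$. For comparison, \citet{BJ} treat all strongly incoherent matrices, but require a regular graph with degree of order $\mu^2r^2$ and normalized second singular value $O(D^{-1/2})$.
\end{remark}

\subsection{Merging and releasing blocks}

The following standard decomposition \citep{KVV} produces well-connected pieces. Spectral gaps refer to the normalized Laplacian.

\begin{lemma}\label{lem:dec}
In a loopless graph with integer weights of total at most $N^6$, one can find in polynomial time disjoint induced subgraphs, called pieces, that contain at least $9/10$ of the weight. Each piece has spectral gap at least $1/(C\log^2N)$, and each of its nodes keeps at least $1/100$ of its degree.
\end{lemma}

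Set
\begin{equation}\label{eq:D}
D=\lceil\mu r(\log N)^{4C_0}\rceil,\qquad D_0=4D,\qquad D_1=100D_0,\qquad D_2=100D_1 .
\end{equation}
The algorithm maintains a set of active indices, a family of \emph{blocks}, and a set of \emph{loose} entries. A block is a fully known submatrix, and blocks may overlap. A loose entry is known and lies in no current block. An active index is \emph{private} if it belongs to exactly one block and has fewer than $D_2$ loose entries. Otherwise it is a \emph{joint}.

The \emph{auxiliary graph} has the joints and the blocks as nodes. Each loose entry gives an edge of weight one, where a private endpoint is replaced by its block. Each joint is linked to every block containing it by an edge of weight $D_2$.

A piece $\cH$ of this graph defines a design as follows. For a block $B\in\cH$ and an index $x$ of $B$, let $t^B_x$ be $D_2$ if $x$ is a joint in $\cH$, the number of loose entries of $\cH$ at $x$ if $x$ is private, and zero otherwise. Then $W_B=\sum_xt^B_x$ is the degree of $B$ in $\cH$. Choose $D_0$ \emph{anchor} rows of $B$, taking private rows first. Increase $t^B$ equally on these rows until its sum over rows is $2W_B$. Do the same for columns, and call the result $\alpha^B$. Put
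\begin{equation}\label{eq:design}
w_{ij}=\one\{(i,j)\text{ is a loose entry of }\cH\}+\sum_{B\in\cH}\frac{\alpha^B_i\alpha^B_j}{2W_B},
\end{equation}
and omit indices of weight zero. If all anchor rows of $B$ are private, the private rows of $B$ in the design form one tied group. The same rule applies to columns. All other indices are single. The subspace attached to a tied group can be read from its block.

\begin{algorithm}[ht]
\caption{\BI}\label{alg}
Start with all indices active, no blocks, and all entries of $\Omega$ loose. While an index is active, apply the first rule that is available. An entry ceases to be loose when a block covers it.
\begin{enumerate}
\item \emph{Drop.} If an index is in no block and has fewer than $D_2$ loose entries, deactivate it and remove those entries.
\item \emph{Absorb.} If an index outside a block has at least $D_0$ loose entries into the block, add it to the block by solving a linear system.
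\item \emph{Release.} If a block has degree less than $D_1D_2$ in the auxiliary graph, remove it. Deactivate its private indices and remove their loose entries. Its entries between two joints become loose, unless another block covers them.
\item \emph{Solve.} Apply Lemma \ref{lem:dec} to the auxiliary graph. Take a piece $\cH$ containing a loose entry or at least two blocks, and solve \eqref{eq:prog} for \eqref{eq:design}. Extend the solution through the anchors to all indices of the blocks of $\cH$. Replace those blocks by the resulting block.
\end{enumerate}
Return the values on $\hat\Omega$, the union of $\Omega$ and all blocks ever formed.
\end{algorithm}

\begin{theorem}\label{thm:main}
For every pattern $\Omega$, Algorithm \ref{alg} stops after $O(N^3)$ steps, and
\[
\hat\Omega\supseteq\cl_R(\Omega)\qquad\text{for all }R\ge\mu r\log^CN .
\]
Under Assumption \ref{ass}, with probability at least $1-N^{-10}$ all returned values equal those of $M_0$. Given $r$ and a bound $\kappa\ge\lambda_1/\lambda_r$, they can be computed to accuracy $\varepsilon\lambda_1$ in time polynomial in $N$ and $\log(\kappa/\varepsilon)$.
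\end{theorem}

\begin{remark}
The algorithm does not need to find $\cl_R(\Omega)$, and an upper bound on $\mu r$ suffices in \eqref{eq:D}. If $\Omega$ determines a generic matrix of rank $R$ up to finitely many choices, then all of $M_0$ is recovered.
\end{remark}

\begin{remark}
Let $\Omega$ consist of $m$ independent draws from any distribution $\Pi$. Among $m+1$ gradients in $\R^{RN}$, at most $RN$ lie outside the span of the others. By exchangeability, the expected $\Pi$-mass outside $\hat\Omega$ is at most $RN/(m+1)$.
\end{remark}

\section{Weighted \emph{softImpute} for noisy entries}\label{sec:noise}

Now suppose that we observe $M_0+\epsilon$ on $\Omega$. The entries of $\epsilon$ are i.i.d.\ $\mathcal N(0,\sigma^2)$, independent of the factors, and $\sigma>0$ is known.

View $\Omega$ as a bipartite graph and process it in rounds, as long as the number $m'$ of unprocessed entries is at least $200DN$. In each round, repeatedly set aside indices of degree below $m'/(2N)$, and apply Lemma \ref{lem:dec} to the rest. On each piece $E$, with minimum degree $D_E$ and $w=\one_E$, solve
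\begin{equation}\label{eq:soft}
\min_Z\ \tfrac12\|\cP_E(M_0+\epsilon-Z)\|_F^2+\tau_E\|Z\|_w,\qquad \tau_E=\frac{2\sigma\log^4N}{\sqrt{D_E}} .
\end{equation}
Let $\hat M$ equal the solution on $E$, and mark $E$ as processed. Entries that are never processed are estimated by their observed values.

\begin{theorem}\label{thm:noise}
Under Assumption \ref{ass}, for every $\Omega$, $\Lambda$ and $\sigma$,
\[
\E\|\cP_\Omega(\hat M-M_0)\|_F^2\le\sigma^2\mu rN\log^CN .
\]
\end{theorem}

\begin{remark}
When $\Omega$ determines the matrix, least squares on the true tangent space at a generic $M_0$ has risk $\sigma^2r(N-r)$. Theorem \ref{thm:noise} matches this oracle up to $\mu\log^CN$, with no signal-to-noise condition.
\end{remark}

\begin{theorem}\label{thm:pred}
Under Assumption \ref{ass}, let $m$ locations be drawn independently from an arbitrary unknown distribution $\Pi$, independently of the factors. Each is observed with independent $\mathcal N(0,\sigma^2)$ noise. For any $L>0$ there is a randomized polynomial-time estimator with
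\[
\E\Big[\one\{\max_{ij}|(M_0)_{ij}|\le L\}\sum_{i,j}\Pi_{ij}(\hat M-M_0)_{ij}^2\Big]\le(\sigma^2+L^2)\,\frac{\mu rN}{m}\,\log^C(Nm).
\]
\end{theorem}

Up to $\mu$ and logarithms, this is the rate that is minimax for bounded rank-$r$ matrices under uniform sampling \citep{KLT}.

\section{Discussion}\label{sec:disc}

For incoherent random factors, no pattern separates efficient completion from identifiability by more than a polylogarithmic factor in the rank. The powers of $\log N$ are large and have not been optimized, and we make no claim about practical performance. The independence of pattern and factors is used throughout. Missingness that depends on the values, as when users rate only the films they like, is not covered. It also remains open whether $R=O(r)$ is attainable for Gaussian factors.

\section{Proofs}\label{sec:proofs}

We write $\|\cdot\|$ for the spectral norm and $\circ$ for the entrywise product. We use the matrix Bernstein inequality \citep{Tropp}. If $X_k$ are independent centered matrices with dimensions at most $N^C$, $\|X_k\|\le b$, and $\|\sum\E X_kX_k^T\|,\|\sum\E X_k^TX_k\|\le s^2$, then $\|\sum X_k\|\le C(s\sqrt t+bt)$ with probability at least $1-N^Ce^{-t}$. For the deviation of a sum of positive semidefinite matrices of norm at most $b$, one may take $s^2$ to be $b$ times the norm of the mean. We also use the Cauchy--Schwarz inequality in the form
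\begin{equation}\label{eq:cs}
X=\sum_k\omega_kx_ky_k^T\quad\Longrightarrow\quad XX^T\preceq\Big\|\sum_k|\omega_k|y_ky_k^T\Big\|\sum_k|\omega_k|x_kx_k^T .
\end{equation}

\subsection{Proofs of Proposition \ref{prop:converse} and Lemma \ref{lem:dec}}

\begin{proof}[Proof of Proposition \ref{prop:converse}]
Choose $\Omega_0\subseteq\Omega$ whose gradients generically form a basis for those of $\Omega$. Near almost every pair of factors, the entries in $\Omega_0\cup\{e\}$ are part of a smooth coordinate system, and the entries in $\Omega$ are functions of those in $\Omega_0$. Where the estimator is correct, coordinate $e$ is a measurable function of the other coordinates. This set is null by Fubini's theorem. Countably many such neighborhoods suffice.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dec}]
Measure volume by original degrees. Let $v$ be the total volume and $\gamma=1/(100\log_2v)$. Starting from one part, repeat two operations on parts with more than one node. Split off a node that has less than $1/100$ of its degree inside its part. Otherwise, if the part has gap below $\gamma^2/2$, split it along the cut supplied by Cheeger's inequality, whose weight is at most $\gamma$ times the volume of either side. The first operation removes weight at most $v/100$ in total. So does the second, because a node lies on the side of smaller volume at most $\log_2v$ times. The total weight is $v/2$. The final parts with more than one node are the pieces.
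\end{proof}

\subsection{Proof of Theorem \ref{thm:piece}}

Here $M_0,U,V$ are restricted to the indices of the design. Put
\[
h=\phi^{-1}\log N,\qquad \ell=\lceil\log N\rceil,\qquad n_c=\lceil h^2\rceil,\qquad \eta=\sqrt{\mu r/D}.
\]
Summing (i) over groups gives $w_y\le W/D$. Hence $D\le N$ and $N^{-1/2}\le\eta\le h^{-C_0/2}$. We write $A\lesssim B$ for $A\le h^CB$, with $C$ independent of $C_0$, and we choose $C_0$ last. Bernstein's inequality is always used, possibly conditionally, at failure level $e^{-h^3}$, so its bound is $\lesssim s+b$. There will be at most $N^Cn_c^{\ell+3}$ uses. They all succeed with probability at least $1-e^{-h^2}$, and every estimate below is asserted on that event.

The letters $a$ and $b$ denote row and column groups. When not otherwise specified, they are the groups of $i$ and $j$. Every definition and statement for rows has a mirror image for columns.

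\paragraph{Test weights and colors.} A row \emph{test weight} is one of the vectors $\pi$ given by
\[
\pi_i=\frac{w_i}W,\qquad \frac{w(i,b)}{w_b},\qquad \frac{Dw_{ij}}{w_b}\ (j\in b,\ b\text{ tied}),\qquad \one_{i\in a}\frac{w_i}{w_a}\ \text{ or }\ \one_{i\in a}\frac{Dw_{ij}}{w_a}\ (a\text{ tied}).
\]
By (i) and (ii), each has sum at most $1$ and entries at most $1/D$. The weights $w^*_{ij}=w_iw_j/W$ have the same marginals as $w$ and satisfy (i) and (ii). Each of their test weights is dominated by one of the first or fourth kind. Put $\bar w=w-w^*$.

Give each index $x$ an independent uniform color $c(x)\in[n_c]$. By Bernstein's inequality, for all $\pi$ and $c$,
\begin{equation}\label{eq:good}
\Big\|\sum_i\pi_i\big(\one_{c(i)=c}\,u_iu_i^T-I/n_c\big)\Big\|\lesssim\eta,\qquad \sum_i\pi_i\one_{c(i)=c}\le 2/n_c .
\end{equation}
In particular $\|\sum\pi_i(u_iu_i^T-I)\|\lesssim\eta$.

Form the direct sum of one copy of $\R$ for each single row and one copy of $\R^r$ for each tied row group. In it, let $\gamma_i(\xi)=e_i$ for single $i$, and $\gamma_i(\xi)=e_a\otimes\xi$ for tied $i$. Put
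\[
f_i=w_a^{-1/2}\gamma_i(u_i),\qquad g_j=w_b^{-1/2}\gamma_j(v_j),\qquad \|Z\|_\circ=\Big\|\sum_{i,j}Z_{ij}f_ig_j^T\Big\| .
\]
From \eqref{eq:good} and (i), for each $j$,
\begin{equation}\label{eq:f}
\Big\|\sum_iw_if_if_i^T-I\Big\|\lesssim\eta,\qquad \Big\|\sum_i(w_{ij}+w_{ij}^*)f_if_i^T\Big\|\le\frac4D .
\end{equation}

\paragraph{Defects.} Let $z=(z_{ij})$ be an array of vectors in $\R^r$ that depends on $j$ only through its group. Let $[z]$ be the least $\beta$ such that, for all $i$, $j$ and row test weights $\pi$,
\[
|z_{ij}|^2\le\beta^2\mu r,\qquad \Big\|\sum_i\pi_iz_{ij}z_{ij}^T\Big\|\le\beta^2,\qquad \Big\|\sum_{i,j}\pi_i\frac{w_{ij}}{w_i}z_{ij}z_{ij}^T\Big\|\le\beta^2 .
\]
This is a norm, and it applies in particular to arrays that do not depend on $j$. For vectors $\zeta_i\in\R^r$ indexed by rows, and for a matrix $Z$, define
\begin{align*}
|\zeta|_{\rm row}&=\max\Big\{\big[(\one_{i\text{ single}}\,\zeta_i/w_i)_i\big],\ \max_{a\text{ tied}}w_a^{-1}\Big\|\sum_{i\in a}u_i\zeta_i^T\Big\|\Big\},\\
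\delta(Z)&=\max\{|ZV|_{\rm row},\,|Z^TU|_{\rm col}\}.
\end{align*}
We call the seminorm $\delta$ the \emph{defect}. We will approximate a subgradient of $\|\cdot\|_w$ in defect by a matrix supported on $E$.

\begin{lemma}\label{lem:conc}
Let $j$ range over a fixed set of columns. Let $\xi_j$ be i.i.d.\ with $\E\xi_j\xi_j^T=I$ and $|\xi_j|^2\lesssim\mu r$, and let $X_j$ be fixed matrices with $r$ columns.
\begin{enumerate}
\item[(a)] If $\|\sum X_jX_j^T\|$, $\|\sum X_j^TX_j\|$ and $\max\|X_j\|$ are all $\lesssim1/D$, then $\|\sum X_j(\xi_j\xi_j^T-I)\|\lesssim\eta$.
\item[(b)] Suppose that $\|\sum_{j\in b}X_j^TX_j\|\lesssim1/D$ for every group $b$, and that $\|\sum_{j\text{ tied}}X_jX_j^T\|$ and $\max_{j\text{ tied}}\|X_j\|$ are $\lesssim1/D$. Let $\bar X$ have block columns $\sum_{j\in b}X_j$. Then
$\|\sum_jX_j\xi_j\gamma_j(\xi_j)^T\|\le\|\bar X\|+h^C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
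If $|\xi|^2\le\nu$ and $A\succeq0$, then $\E(\xi\xi^T-I)A(\xi\xi^T-I)\preceq\nu\|A\|I$. Apply this with $A=I$ and, since the $\xi_j$ have a common law, with $A=\sum X_j^TX_j$. Both variances in (a) are then $\lesssim\eta^2$, and each summand has norm $\lesssim\eta^2$. This proves (a).

In (b), the tied part differs from the corresponding part of $\bar X$ by $\sum X_j(\xi_j\xi_j^T-I)(e_b\otimes I)^T$. The same computation, with the second variance now block diagonal, shows that this has norm $\lesssim\eta$. After this replacement, the matrix times its transpose is
\[
\bar X\bar X^T+\sum_{j\text{ single}}X_j(\xi_j\xi_j^T-I)X_j^T .
\]
Since $\|X_j\xi_j\xi_j^TX_j^T\|\lesssim\eta^2$, the last sum has norm $\lesssim\eta\|\bar X\|+\eta^2$. Take square roots.
\end{proof}

\begin{lemma}\label{lem:side}
Condition on row variables satisfying \eqref{eq:good}. Fix $z$, and let $j$ and $\xi_j$ be as in Lemma \ref{lem:conc}.
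\begin{enumerate}
\item[(a)] Let $\omega$ be fixed with $|\omega_{ij}|\le w_{ij}+w^*_{ij}$, and put $X_j=w_b^{-1/2}\sum_i\omega_{ij}f_iz_{ij}^T$. Then $\|\bar X\|\le3[z]$ and $\|\sum_jX_j\xi_j\gamma_j(\xi_j)^T\|\le\|\bar X\|+h^C\eta[z]$.
\item[(b)] The vectors $\zeta_i=\sum_jw_{ij}(\xi_j\xi_j^T-I)z_{ij}$ satisfy $|\zeta|_{\rm row}\lesssim\eta[z]$. If $z$ does not depend on $j$, the same holds with $w^*$ in place of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale so that $[z]=1$.

(a) By \eqref{eq:cs} and \eqref{eq:f}, $X_j^TX_j\preceq4(Dw_b)^{-1}\sum_i|\omega_{ij}|z_{ij}z_{ij}^T$. The test weights bound the sum over $j\in b$ by $8/D$, and one tied term by $8/D^2$. For tied $j$, also $X_jX_j^T\preceq2D^{-1}\sum_i|\omega_{ij}|f_if_i^T$, and these sum to at most $8/D$. So Lemma \ref{lem:conc}(b) applies. Applying \eqref{eq:cs} to each block column gives $\bar X\bar X^T\preceq2\sum_{i,j}|\omega_{ij}|f_if_i^T\preceq8I$.

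(b) Let $P_{ij}=w_{ij}/w_i$, which is at most $1/D$ for single $i$. We use Lemma \ref{lem:conc}(a) three times. First, for single $i$, the choice $X_j=P_{ij}z_{ij}^T/\sqrt{\mu r}$ gives $|\zeta_i|/w_i\lesssim\eta\sqrt{\mu r}$.

Second, for a test weight $\pi$, let $X_j$ have rows $\sqrt{\pi_i}P_{ij}z_{ij}^T$, indexed by single $i$. The definition of $[z]$ gives $\|X_j\|\le1/D$, $\|\sum X_j^TX_j\|\le1/D$, and
\[
\sum_j|X_j^Tx|^2\le\sum_{i,j}x_i^2P_{ij}^2\le|x|^2/D .
\]
Hence $\|\sum_{i\text{ single}}\pi_i\zeta_i\zeta_i^T/w_i^2\|\lesssim\eta^2$.

Third, for tied $a$, let $X_j=w_a^{-1}\sum_{i\in a}w_{ij}u_iz_{ij}^T$. By \eqref{eq:cs} and the fifth test weight, $\|X_j\|\le2/D$ and
\[
X_jX_j^T\preceq\frac1{Dw_a}\sum_{i\in a}w_{ij}u_iu_i^T,\qquad X_j^TX_j\preceq\frac2{Dw_a}\sum_{i\in a}w_{ij}z_{ij}z_{ij}^T .
\]
By the fourth test weight, both sum over $j$ to at most $2/D$. Hence $\|\sum_{i\in a}u_i\zeta_i^T\|\lesssim\eta w_a$. The proof for $w^*$ is identical, by domination of its test weights.
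\end{proof}

\begin{lemma}\label{lem:gap}
$\|\bar w\circ UV^T\|_\circ\le1-\phi+h^C\eta$.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:side}(a) with $\omega=\bar w$, $z_{ij}=u_i$ and $\xi_j=v_j$. It remains to bound
\[
\bar X^T=\sum_i(x_i\otimes I)u_i\gamma_i(u_i)^T,\qquad x_i=\big(\bar w(i,b)/\sqrt{w_aw_b}\big)_b .
\]
By (i), $|x_i|^2\le4w_i/(Dw_a)$. This sums to at most $4/D$ over a group, and is at most $4/D^2$ for tied $i$. Moreover
\[
\sum_{i\text{ tied}}\langle x_i,y\rangle^2\le\sum_{i\text{ tied}}\frac{2w_i}{w_a}\sum_b\frac{|\bar w(i,b)|}{w_b}y_b^2\le\frac{4|y|^2}D .
\]
So Lemma \ref{lem:conc}(b) applies to the rows. Its matrix of block sums is $(\bar w(a,b)/\sqrt{w_aw_b})^T\otimes I$. The first factor is the transpose of the matrix in (iii) with its top singular component removed, so its norm is at most $1-\phi$.
\end{proof}

For a set $S$ of colors, call an index \emph{revealed} if its color is in $S$, and \emph{hidden} otherwise. Let $\cF_S$ record which indices are revealed, together with their colors and vectors. A random matrix is \emph{$S$-local} if it is $\cF_S$-measurable and vanishes on hidden rows and on hidden columns. The next lemma is the golfing step: one fresh color reduces the defect by a factor of about $\eta$.

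\begin{lemma}\label{lem:round}
Let $|S|\le2\ell+2$ and $c\notin S$, and let $Z$ be $S$-local. There is an $(S\cup\{c\})$-local matrix $Y$ with
\[
\delta(Z-Y)\lesssim\eta\,\delta(Z),\qquad \|Y\|_\circ\lesssim\delta(Z),\qquad |Y_{ij}|\lesssim\mu r\,w_{ij}\,\delta(Z).
\]
For a plain design, also $\|Y\|_F\lesssim\sqrt{\mu r|E|}\,\delta(Z)$.
\end{lemma}

\begin{proof}
Since $\delta(Z)$ is $\cF_S$-measurable, we may assume that it equals one.

\emph{Step 1: the hidden graph.} Its nodes are all groups except the revealed singles. Its weights $w'(a,b)$ count only entries with both indices hidden. By \eqref{eq:good}, each node loses at most a fraction $4|S|/n_c\le\phi/4$ of its weight. Deleting nodes does not increase the second singular value in (iii). The normalized matrix of further deleted weights has norm at most $\phi/4$, by the Schur test. After renormalization, the second singular value is therefore at most $(1-3\phi/4)/(1-\phi/4)\le1-\phi/2$. These properties are $\cF_S$-measurable, and we set $Y=0$ if they fail or if the construction below is undefined.

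\emph{Step 2: a matrix-valued flow.} For a revealed single row $i$, put
\[
\rho_i=(ZV)_i\Big/\sum_{j\text{ hidden}}w_{ij}.
\]
The denominator is at least $w_i/2$. Put $\rho_i=0$ for other rows, and define $\rho_j$ from $Z^TU$ in the same way. Both arrays have $[\rho]\le2$. Let
\[
\Gamma_a=\sum_{i\in a}\sum_jZ_{ij}u_iv_j^T,\qquad \Gamma_b=\sum_{j\in b}\sum_iZ_{ij}u_iv_j^T .
\]
We seek $r\times r$ matrices $\Phi_{ab}$ such that, with
\[
A_i=\sum_jw_{ij}\rho_jv_j^T+\sum_{j\text{ hidden}}w_{ij}\Phi_{ab},\qquad A_j=\sum_iw_{ij}u_i\rho_i^T+\sum_{i\text{ hidden}}w_{ij}\Phi_{ab}
\]
for hidden $i$ and $j$ respectively, every node of the hidden graph satisfies
\begin{equation}\label{eq:flow}
\sum_{i\in a\text{ hidden}}A_i=\Gamma_a,\qquad \sum_{j\in b\text{ hidden}}A_j=\Gamma_b .
\end{equation}
Move the terms with $\rho$ to the right. The equations become $\sum_bw'(a,b)\Phi_{ab}=T_a$ and $\sum_aw'(a,b)\Phi_{ab}=T_b$. By \eqref{eq:cs} and the second test weight, $\|T_a\|\le Cw_a$ and $\|T_b\|\le Cw_b$. Also $\sum_aT_a=\sum_bT_b$, since each side equals $U^TZV$ minus the sum of $\Gamma_x$ over all revealed single rows and columns $x$.

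Let $P$ be the random walk on the hidden graph. The function $t_a=T_a/w'_a$, $t_b=-T_b/w'_b$ has stationary mean zero. Hence $\psi=\frac12\sum_{k\ge0}(\frac{I+P}2)^kt$ solves $(I-P)\psi=t$. After $k$ steps the lazy walk is within $\min\{2,N^4(1-\phi/4)^k\}$ of stationarity in $\ell_1$, so all values of $\psi$ have norm at most $Ch$. Then $\Phi_{ab}=\psi_a-\psi_b$ solves \eqref{eq:flow}, is $\cF_S$-measurable, and has norm $\lesssim1$. Set $\Phi_{ab}=0$ if either group is a revealed single.

\emph{Step 3: sampling the flow.} Let $\chi_x=(n_c-|S|)\one_{c(x)=c}$ and
\[
Y_{ij}=w_{ij}\big(\chi_j\langle\rho_i,v_j\rangle+\chi_i\langle u_i,\rho_j\rangle+\chi_i\chi_j\,u_i^T\Phi_{ab}v_j\big).
\]
This matrix is $(S\cup\{c\})$-local and satisfies the entrywise bound. Given $\cF_S$, the hidden vectors $\sqrt{\chi_i}u_i$ and $\xi_j=\sqrt{\chi_j}v_j$ form two independent i.i.d.\ families. They are isotropic, with squared norms $\lesssim\mu r$.

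Put $z_{ij}=\rho_i+\chi_i\Phi_{ab}^Tu_i$. For its second term, each matrix in the definition of $[\,\cdot\,]$ is a sum over hidden $i$ of independent positive semidefinite matrices of norm $\lesssim\mu r/D$, and the sum has mean $\lesssim1$. Hence $[z]\lesssim1$.

Now $Y_{ij}=w_{ij}\chi_j\langle z_{ij},v_j\rangle+w_{ij}\chi_i\langle u_i,\rho_j\rangle$. Condition also on the rows and apply Lemma \ref{lem:side}(a) to the first term. Its single columns carry an extra factor $\sqrt{n_c-|S|}\lesssim1$. Apply the mirror statement to the second term. This gives $\|Y\|_\circ\lesssim1$. For a plain design, the Frobenius bound follows from $\sum_iw_{ij}\langle z_{ij},v_j\rangle^2\le\mu r\,w_j[z]^2$ and its mirror image.

\emph{Step 4: the new defect.} Let $\zeta_i=\sum_{j\text{ hidden}}w_{ij}(\xi_j\xi_j^T-I)z_{ij}$. Lemma \ref{lem:side}(b) gives $|\zeta|_{\rm row}\lesssim\eta$. Direct substitution shows that
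\[
(YV)_i-\zeta_i=\begin{cases}(ZV)_i,&i\text{ revealed and single},\\ 0,&i\text{ revealed and tied},\\ \chi_iA_i^Tu_i,&i\text{ hidden}.\end{cases}
\]
For a hidden single, \eqref{eq:flow} gives $A_i=0$. Thus $((Y-Z)V)_i=\zeta_i$ for every single $i$. For tied $a$, \eqref{eq:flow} gives
\[
\sum_{i\in a}u_i((Y-Z)V)_i^T=\sum_{i\in a}u_i\zeta_i^T+\sum_{i\in a\text{ hidden}}(\chi_iu_iu_i^T-I)A_i .
\]
Given $\cF_S$, apply Lemma \ref{lem:conc}(a) to each of the two parts of $A_i^T/w_a$. The part with $\Phi$ has norm $\lesssim w_i/w_a\le1/D$, and these norms sum to $\lesssim1$. The part $w_a^{-1}\sum_jw_{ij}v_j\rho_j^T$ is handled by \eqref{eq:cs}, as in the third case of Lemma \ref{lem:side}(b), with the column test weights $(Dw_{ij}/w_a)_j$ and $(w(a,j)/w_a)_j$. So the last sum has norm $\lesssim\eta w_a$. The construction is symmetric in rows and columns, which finishes the proof.
\end{proof}

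The subgradient at $M_0$ depends on all the colors. The next lemma splits it into terms that depend on few colors, uniformly in $\Lambda$. Let $\tilde U$ and $\tilde V$ have rows $\sqrt{w_i/W}u_i^T$ and $\sqrt{w_j/W}v_j^T$. The \emph{sign} of a matrix is obtained by replacing its nonzero singular values by one.

\begin{lemma}\label{lem:sign}
The sign of $\tilde U\Lambda\tilde V^T$ is $\tilde UK\tilde V^T$, where $K=I+\sum_{|S|\le\ell}K_S+K'$. Here $K_S$ is $\cF_S$-measurable, $\sum\|K_S\|\lesssim\eta$, and $\|K'\|\le h^{-\ell}$.
\end{lemma}

\begin{proof}
Write $\tilde U^T\tilde U=I+F$ and $\tilde V^T\tilde V=I+G$. By \eqref{eq:good}, $F=\sum_cF_c$ and $G=\sum_cG_c$, with symmetric $\cF_{\{c\}}$-measurable terms and $s:=\sum_c(\|F_c\|+\|G_c\|)\lesssim\eta$.

Let $\mathcal T$ multiply entry $(k,l)$ by $\lambda_k/(\lambda_k+\lambda_l)$. For $k\ne l$, this is the probability that an exponential clock of rate $\lambda_k$ rings before an independent one of rate $\lambda_l$. So $\mathcal T$ is an average of strict triangular truncations in random orders, plus half the diagonal. A dyadic decomposition of the triangle shows that $\|\mathcal T(A)\|\le\theta\|A\|$, with $\theta=2+\log_2r$.

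Solve the equation
\[
X=\mathcal T\big(G-F-X^TF-FX-X^TX-X^TFX\big)
\]
as a series, without constant term, of multilinear expressions in the $F_c$ and $G_c$. The sums of the norms of the terms of each degree are majorized by the power series solution of $x=\theta(2s+2sx+x^2+sx^2)$. At $s=1/(100\theta^2)$ the right side maps $[0,1/(10\theta)]$ into itself. So the majorant converges there, with value at most $1/10$.

Consequently the terms of degree $k$ in $K=(I+X)(I+G)^{-1}$ have total norm at most $2(100\theta^2s)^k$. Each depends on at most $k$ colors. Group the terms with $1\le k\le\ell$ by their color sets, and let $K'$ be the sum of the higher terms. The norm bounds follow.

The argument of $\mathcal T$ is symmetric. It therefore equals $X+X^T$, and $X\Lambda$ is symmetric. The first fact says that $(I+X)^T(I+F)(I+X)=I+G$. So $Q=\tilde UK\tilde V^T$ is a partial isometry from the column space of $\tilde V$ onto that of $\tilde U$. The matrices $(I+tX)\Lambda$, $0\le t\le1$, are symmetric and invertible, hence positive definite. Thus $Q(\tilde U\Lambda\tilde V^T)^T=\tilde U(I+X)\Lambda\tilde U^T\succeq0$, which identifies $Q$ as the sign.
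\end{proof}

Let $T$ be the space of admissible matrices of the form $AV^T+UB^T$, and let $\cP_T$ be the orthogonal projection onto it. Let $P_U$ and $P_V$ project onto the column spaces of $U$ and $V$, orthogonally for the inner products weighted by $w_i$ and $w_j$. For admissible $\Delta$, the matrix $\Delta_\perp=(I-P_U)\Delta(I-P_V)^T$ is admissible, and $\Delta-\Delta_\perp\in T$.

\begin{proposition}\label{prop:cert}
Every $\Delta\in T$ satisfies $\|\Delta\|_F\le N^C\|\cP_E\Delta\|_F$. There is a matrix $Y$ supported on $E$, with $\|Y\|_F\le N^C$, such that every admissible $\Delta$ satisfies
\begin{equation}\label{eq:cert}
\|M_0+\Delta\|_w\ge\|M_0\|_w+\langle Y,\Delta\rangle+\tfrac\phi2\|\Delta_\perp\|_w .
\end{equation}
For a plain design, $\|Y\|_F^2\lesssim\mu r|E|$.
\end{proposition}

\begin{proof}
Let $Z$ be $S$-local, with $|S|\le\ell+2$. Apply Lemma \ref{lem:round} to $\ell$ successive residuals, using a new color each time. For large $C_0$, each application divides the defect by at least $h$. The sum $\mathcal R(Z)$ of the corrections is supported on $E$, and
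\begin{equation}\label{eq:route}
\delta(Z-\mathcal R(Z))\le h^{-\ell}\delta(Z),\qquad \|\mathcal R(Z)\|_\circ\lesssim\delta(Z),\qquad \|\mathcal R(Z)\|_F\le N^C\delta(Z).
\end{equation}
Note that $h^{-\ell}\le N^{-\log\log N}$.

\emph{Step 1: exact corrections.} Write $\Delta\in T$ as $AV^T+UB^T$ with $A=\Delta V(V^TV)^{-1}$. By \eqref{eq:good}, the Gram matrices of $U$, $V$ and their restrictions to tied groups are all $\succeq I/2$. So $\|A\|_F,\|B\|_F\le C\|\Delta\|_F$. On a tied group, admissibility gives $A_{a,\cdot}=U_{a,\cdot}H_a$ with $\|H_a\|_F\le C\|\Delta\|_F$, and similarly for $B$. The definition of $\delta$ now gives $|\langle Z,\Delta\rangle|\le N^C\delta(Z)\|\Delta\|_F$ for every $Z$. That is,
\begin{equation}\label{eq:PT}
\|\cP_TZ\|_F\le N^C\delta(Z).
\end{equation}
Apply \eqref{eq:route} to all the matrices $\one_{c(i)=c}\one_{c(j)=c'}e_ie_j^T$, and extend linearly from the basis $e_ie_j^T$. This gives a linear map $\mathcal R_0$ into matrices supported on $E$, of norm at most $N^C$, with $\|\cP_T(Z-\mathcal R_0Z)\|_F\le\frac12\|Z\|_F$. So $\cP_T\mathcal R_0$ is invertible on $T$. Every $\Delta\in T$ therefore equals $\cP_TY_\Delta$ for some $Y_\Delta$ supported on $E$, with $\|Y_\Delta\|_F\le N^C\|\Delta\|_F$. The first claim follows from $\|\Delta\|_F^2=\langle Y_\Delta,\cP_E\Delta\rangle$.

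\emph{Step 2: the certificate.} Put $Y^*=w^*\circ UKV^T$ and $Y^0=w\circ UV^T$. Then
\[
Y^*-Y^0=-\bar w\circ UV^T+\sum_Sw^*\circ UK_SV^T+w^*\circ UK'V^T .
\]
Split each term except the last according to the row color $c$ and the column color $c'$. Each resulting matrix $Z$ is local for at most $\ell+2$ colors.

If $Z$ comes from $\bar w\circ UV^T$, then $\sum_j\bar w_{ij}=0$ gives
\[
(ZV)_i=n_c^{-1}\sum_j\bar w_{ij}\big(n_c\one_{c(j)=c'}v_jv_j^T-I\big)\one_{c(i)=c}u_i .
\]
So $\delta(Z)\lesssim\eta$, by Lemma \ref{lem:side}(b) and its mirror image. If $Z$ comes from $K_S$, then $(ZV)_i=w_i\one_{c(i)=c}Hu_i$ for one matrix $H$ with $\|H\|\le2\|K_S\|$, and similarly for columns. So $\delta(Z)\le4\|K_S\|$. In the same way, the last term has defect at most $4h^{-\ell}$.

Add all the matrices $\mathcal R(Z)$ to $Y^0$. Since the defects sum to $\lesssim\eta$, the result differs from $Y^*$ by at most $5h^{-\ell}$ in defect. By \eqref{eq:PT} and Step 1, a further correction of Frobenius norm at most $N^Ch^{-\ell}$ gives $Y$ supported on $E$, with
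\[
\cP_T(Y-Y^*)=0,\qquad \|Y-Y^0\|_\circ\lesssim\eta .
\]
The bounds on $\|Y\|_F$ follow from Lemma \ref{lem:round} and, for a plain design, from $\|Y^0\|_F^2\le2\mu r|E|$. By \eqref{eq:cs} and \eqref{eq:f}, $\|w^*\circ U(K-I)V^T\|_\circ\le4\|K-I\|\lesssim\eta$. Hence Lemma \ref{lem:gap} gives $\|Y-Y^*\|_\circ\le1-\phi+h^C\eta$.

\emph{Step 3: duality.} An admissible $\Delta$ has the form $\Delta_{ij}=f_i^THg_j$, and \eqref{eq:f} gives $\|H\|_*\le(1+h^C\eta)\|\Delta\|_w$. Applying this to $\Delta_\perp$, for large $C_0$,
\[
|\langle Y-Y^*,\Delta\rangle|=|\langle Y-Y^*,\Delta_\perp\rangle|\le(1-\phi/2)\|\Delta_\perp\|_w .
\]
By Lemma \ref{lem:sign}, the usual subgradient inequality for the nuclear norm reads
\[
\|M_0+\Delta\|_w\ge\|M_0\|_w+\langle Y^*,\Delta\rangle+\|\Delta_\perp\|_w .
\]
The two displays give \eqref{eq:cert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:piece}]
If $M_0+\Delta$ solves \eqref{eq:prog}, then $\langle Y,\Delta\rangle=0$, and \eqref{eq:cert} forces $\Delta_\perp=0$. So $\Delta\in T$ and $\cP_E\Delta=0$, which gives $\Delta=0$.
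\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Ties in Algorithm \ref{alg} are broken by a fixed rule. Its sequence of blocks and designs then depends on $\Omega$ alone. If $D_2>N$, only Drop is ever used. So we may assume $D_2\le N$ when discussing the other rules.

\begin{lemma}\label{lem:stop}
Solve always finds a suitable piece. Every block has at least $D_1$ rows and $D_1$ columns, and there are $O(N^3)$ steps.
\end{lemma}

\begin{proof}
We argue by induction on the steps. While there are $O(N^3)$ blocks, the auxiliary graph has weight $O(N^5)$, so Lemma \ref{lem:dec} applies. When Solve is reached, joints have degree at least $D_2$ and blocks have degree at least $D_1D_2$. Within a piece, therefore,
\begin{equation}\label{eq:deg}
\text{joints have degree at least }D_1,\qquad W_B\ge D_0D_2 .
\end{equation}

Suppose that no piece is suitable. Then all loose entries are cut, and each joint keeps at most one link. A joint that keeps a link either loses another link, or has at least $D_2$ loose entries. Each loose entry is counted at most twice in this way. So the weight cut is at least half the weight kept, contrary to Lemma \ref{lem:dec}.

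A new block either contains an old block or, by \eqref{eq:deg}, contains a bipartite graph of minimum degree at least $D_1$. This proves the size bound.

A released block has fewer than $D_1$ joints, so it has a private index. Hence each Drop or Release deactivates an index, and there are at most $N$ of these steps. Consider twice the number of loose entries plus the number of blocks. It starts below $N^2$, rises by at most $N^2$ at a Release, does not rise at a Drop, and falls at every Absorb or Solve. This bounds both the number of steps and the number of blocks.
\end{proof}

\begin{lemma}\label{lem:design}
Each Solve step uses a $(D,\log^{-3}N)$-design.
\end{lemma}

\begin{proof}
By \eqref{eq:deg}, $t^B_x\le D_2\le W_B/D_0$. The amount added at an anchor lies between $W_B/D_0$ and $2W_B/D_0$. Thus $\alpha^B_x\le3W_B/D_0$. The degree $w_x$ is $\sum_B\alpha^B_x$ plus the number of loose entries of $\cH$ at $x$. It follows that $w_x\ge1$ and $W\le N^6$.

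Let $x$ be single. An entry inside a block has $w_{xy}\le3w_x/(2D_0)$. If $x$ has a loose entry in $\cH$, then $x$ is a joint of $\cH$ or a private anchor, so $w_x\ge D_0$. This gives (i) for singles.

Let $a$ be a tied group from $B$. It contains all anchors on its side, so $w_a\ge W_B\ge D_0^2$. If $y$ is an index of $B$, then $w(a,y)\le\alpha^B_y\le3W_B/D_0$. Otherwise $w(a,y)<D_0$, because Absorb is unavailable. For $x\in a$ we have $w_x\le4W_B/D_0$ and $w_{xy}\le5W_B/D_0^2$. Since $D_0=4D$, conditions (i) and (ii) hold.

For (iii), let $\psi$ be a real function on the indices, and put $\mathcal E=\sum w_{ij}(\psi_i-\psi_j)^2$. Let $\psi_B$ be its average under $\alpha^B$. Expanding about the row mean and the column mean shows that
\[
\sum_x\alpha^B_x(\psi_x-\psi_B)^2\le\sum_{i,j}\frac{\alpha^B_i\alpha^B_j}{2W_B}(\psi_i-\psi_j)^2 .
\]
Now $\psi$ is defined on the nodes of $\cH$. Its Dirichlet form there is at most $3\mathcal E$: use $t^B\le\alpha^B$, and the triangle inequality through the private endpoints of each loose entry.

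Let $\bar\psi$ be the degree-weighted mean on $\cH$. The loose entries at a private index $x$ of $B$ have weight at most $\alpha^B_x$, and $\sum_x\alpha^B_x=4W_B$. Therefore
\[
\sum_xw_x(\psi_x-\bar\psi)^2\le4\mathcal E+16\sum_{y\in\cH}\deg_\cH(y)(\psi_y-\bar\psi)^2\le C\mathcal E\log^2N,
\]
by the gap of $\cH$. Restricting to functions that are constant on groups proves (iii).
\end{proof}

\begin{lemma}\label{lem:tensor}
Let a bipartite graph $E'$ on at most $N$ indices have at most $D_2^2$ edges and maximum degree at most $D_2\le N$. For generic vectors of dimensions at least $k=\lceil D_2\log^3N\rceil$, the matrices $\bp_i\bq_j^T$, $(i,j)\in E'$, are linearly independent.
\end{lemma}

\begin{proof}
One example suffices. Take independent uniform vectors in $\{\pm k^{-1/2}\}^k$. Bernstein's inequality gives two facts with probability tending to one. First, $\|\sum_i\deg(i)\bp_i\bp_i^T\|\le CD_2\log N$. Second, for every $j$, the Gram matrix of $\{\bp_i:(i,j)\in E'\}$ is $\succeq I/2$. Indeed, it has mean $I$ and is a sum of $k$ independent terms of norm at most $D_2/k$.

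Fix such vectors $\bp_i$, and let $G=(\langle\bp_i,\bp_{i'}\rangle)$ be indexed by pairs of edges. The first fact bounds $\|G\|$. The Gram matrix of the $\bp_i\bq_j^T$ is $k^{-1}\sum_{l\le k}Q_lGQ_l$, where the diagonal matrix $Q_l$ holds the signs of the $l$th coordinates of the $\bq_j$. The summands are independent and have norm at most $C/\log^2N$. The mean is block diagonal by columns, and is $\succeq I/2$ by the second fact. So the sum is positive definite with probability tending to one.
\end{proof}

\begin{lemma}\label{lem:closure}
If $R\ge2D_2\log^3N$, then $\cl_R(\Omega)\subseteq\hat\Omega$.
\end{lemma}

\begin{proof}
Fix generic $\bp_i,\bq_j\in\R^R$. For a matrix $\omega$, call $\sum_j\omega_{ij}\bq_j$ its force at row $i$, and $\sum_i\omega_{ij}\bp_i$ its force at column $j$. A \emph{stress} is a matrix all of whose forces vanish. It is the same thing as a linear relation among the gradients.

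Suppose that $e\in\cl_R(\Omega)\setminus\hat\Omega$. We claim that, after every step, both indices of $e$ are active, and there is a stress $\omega$ with $\omega_e\ne0$ that is supported on $e$, the loose entries and the current blocks. This is a contradiction at termination. The claim holds initially. Absorb and Solve preserve it, since they only enlarge the permitted support.

At a Drop, the index meets at most $D_2\le R$ entries of the support. The vectors at their other ends are independent, so $\omega$ vanishes on these entries. In particular $e$ is not among them.

Now let a block $B$ be released. Let $E'$ consist of those loose entries, and possibly $e$, that have an endpoint private to $B$. Their other endpoints lie outside $B$. We have $|E'|\le D_1D_2$, and all degrees in $E'$ are at most $D_2$. At private indices the degree bound holds by definition, and at outside indices it holds because Absorb is unavailable.

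Let $\bar\bp_i$ be the image of $\bp_i$ modulo the span of the vectors of the joint rows of $B$. Define $\bar\bq_j$ similarly. Evaluate $\sum_{(i,j)\in B}\omega_{ij}\bar\bp_i\bar\bq_j^T$ once from the vanishing forces at the private rows of $B$, and once from those at its private columns. The joints of $B$ contribute nothing. Equating the results gives
\[
\sum_{(i,j)\in E'}\pm\,\omega_{ij}\,\bar\bp_i\bar\bq_j^T=0,
\]
where the sign records which endpoint is in $B$. No endpoint is a joint of $B$. So these vectors are generic in spaces of dimension at least $R-D_1$, and Lemma \ref{lem:tensor} shows that $\omega$ vanishes on $E'$. In particular $e\notin E'$.

The restriction $\omega|_B$ now has zero force at every private index. Hence $X=\sum_B\omega_{ij}\bp_i\bq_j^T$ has its column space in the span of the $\bp_i$ of the joint rows, and its row space in the span of the $\bq_j$ of the joint columns. So $X=\sum\omega'_{ij}\bp_i\bq_j^T$ for some $\omega'$ supported on pairs of joints of $B$. The vectors of these joints are linearly independent, so $X$ determines the forces at them. Thus $\omega'$ has the same forces as $\omega|_B$. Replacing $\omega|_B$ by $\omega'$ gives the required stress after the Release.
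\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:stop} and \ref{lem:closure} give the first statement. The algorithm uses polynomially many sets of at least $D_0$ rows or columns, as sides of blocks, as anchors, or in Absorb. These sets are fixed by $\Omega$. By Bernstein's inequality, the empirical second moments of the factors on all of them are $\succeq I/2$, except with probability $N^{-11}$. By Lemma \ref{lem:design}, Theorem \ref{thm:piece} and a union bound, all the programs \eqref{eq:prog} are exact, except with probability $N^{-11}$.

On these events, a correct block reveals the column spaces of $U$ and $V$ on its indices. Any row or column with $D_0$ known entries in it, as used by the algorithm, then extends uniquely. By induction, every block is correct.

It remains to treat finite precision. Scale so that $\lambda_1=1$. Proposition \ref{prop:cert}, applied after projection onto the admissible subspace $\mathcal A$, shows that every $Z$ satisfies
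\[
\|Z-M_0\|_F\le N^C\Big\{(\|Z\|_w-\|M_0\|_w)_++\|\cP_E(Z-M_0)\|_F+\operatorname{dist}(Z,\mathcal A)\Big\}.
\]
Suppose that all known entries have error at most $\varepsilon'$. The submatrices from which subspaces are read have $r$th singular value at least $1/\kappa$. So their leading singular subspaces have error at most $(N\kappa)^C\varepsilon'$. Relax the constraints of \eqref{eq:prog} by an amount of this order, so that a ball of radius $\varepsilon'$ about $M_0$ is feasible. The ellipsoid method solves the relaxed program to accuracy $\varepsilon'$ in time polynomial in $N$ and $\log(\kappa/\varepsilon')$. By the display, the output has error at most $(N\kappa)^C\varepsilon'$. Each linear extension loses a factor of the same form. There are $O(N^4)$ such operations, so it suffices to start with $O(N^4\log(N\kappa)+\log(1/\varepsilon))$ bits.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:noise}--\ref{thm:pred}}

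\begin{proof}[Proof of Theorem \ref{thm:noise}]
Setting aside indices removes at most $m'/2$ entries. So a round processes at least $9m'/20$ entries, and there are $O(\log N)$ rounds. Each piece has $D_E\ge m'/(200N)\ge D$, and is a plain $(D,\phi)$-design with $\phi=\log^{-3}N$. The unprocessed entries contribute at most $200DN\sigma^2$ to the risk.

Fix a piece and condition on the factors. Write $\cP_E\epsilon=\epsilon_1+\epsilon_2$, where $\epsilon_1$ is the orthogonal projection onto $\cP_E(T)$. If the piece has $N_E$ indices, then $\E\|\epsilon_1\|_F^2\le\sigma^2rN_E$.

The matrix $(\one_E(i,j)\epsilon_{ij}/\sqrt{w_iw_j})$ is a Gaussian series with variance parameter $s^2\le\sigma^2/D_E$. Its norm exceeds $t$ with probability at most $Ne^{-t^2/(2s^2)}$ \citep{Tropp}. Since $\epsilon_1$ and $\epsilon_2$ are independent centered Gaussians, Anderson's inequality gives the same tail bound for $\|\epsilon_2\|_\circ$. So $\|\epsilon_2\|_\circ\le\tau_E\phi/2$, except with probability $Ne^{-(\log N)^2/2}$.

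Let $M_0+\Delta$ solve \eqref{eq:soft}. Since $\epsilon_2$ is orthogonal to $T$, we have $\langle\epsilon_2,\Delta\rangle\le\|\epsilon_2\|_\circ\|\Delta_\perp\|_w$. Compare the objective with its value at $M_0$ and use \eqref{eq:cert}:
\[
\tfrac12\|\cP_E\Delta\|_F^2\le\langle\epsilon_1+\epsilon_2-\tau_EY,\Delta\rangle-\tfrac12\tau_E\phi\|\Delta_\perp\|_w\le\big(\|\epsilon_1\|_F+\tau_E\|Y\|_F\big)\|\cP_E\Delta\|_F .
\]
On the good events, the piece therefore contributes at most $\sigma^2\mu r(N_E+|E|/D_E)\log^CN$. Within a round, $\sum N_E\le N$ and $\sum|E|/D_E\le200N$.

Finally, the optimality condition of \eqref{eq:soft} always bounds each fitted residual by $\tau_E\sqrt{w_iw_j}\le\tau_EN$. The bad events have probability smaller than any fixed power of $1/N$. By the Cauchy--Schwarz inequality they contribute at most $\sigma^2$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pred}]
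Add independent Gaussian noise so that each observation has variance $s^2=\sigma^2+L^2$.

First consider $m+1$ observations, at locations $e_1,\dots,e_{m+1}$. Let $\Omega_l$ contain the entries that occur between $2^l$ and $2^{l+1}-1$ times. Average the observations at each such entry, and add noise to make the variance exactly $s^2/2^l$. Apply the estimator of Theorem \ref{thm:noise} to each $\Omega_l$, and call the combined result $\check M$. Conditionally on the locations,
\[
\E\sum_{k\le m+1}(\check M-M_0)_{e_k}^2\le\sum_{0\le l\le\log_2(m+1)}2^{l+1}\,\frac{s^2}{2^l}\,\mu rN\log^CN\le s^2\mu rN\log^C(Nm).
\]
The procedure is symmetric in the observations. So the expected squared error at $e_{m+1}$ is at most this bound divided by $m+1$.

Given only $m$ observations and a target entry $e$, append an artificial observation at $e$, uniform on $[-s,s]$, and let $\hat M_e=\check M_e$. If $|(M_0)_e|\le L\le s$, the uniform density is at most $e^2\sqrt{\pi/2}<10$ times the $\mathcal N((M_0)_e,s^2)$ density. Hence, given everything else, the expected squared error is at most ten times that with a real observation. Averaging over $e\sim\Pi$ proves the bound.

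The estimator solves polynomially many convex programs. Since \eqref{eq:soft} is strongly convex in the fitted values, solving them to inverse polynomial accuracy relative to $s^2$ suffices.
\end{proof}

\end{document}
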